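\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\D{{\mathbb D}}
\def\Qb{\overline{\mathbb Q}}
\def\Gm{{\mathbb G}_m}
\def\Lb{\overline L}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\title[The DeMarco--Mavraki conjecture for skew products]{The DeMarco--Mavraki conjecture for polynomial skew products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study unlikely intersections for polynomial skew products in any number of variables, over parameter spaces of any dimension. There are three main results.
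\begin{enumerate}
\item The relative Dynamical Manin--Mumford Conjecture of DeMarco and Mavraki holds for every subvariety in every complex family of regular polynomial skew products.
\item If the orbit closure of a marked point has dimension $\rho$, then the subvarieties of codimension less than $\rho$ on which the point is preperiodic are not Zariski dense in the parameter space.
\item As consequences, Zhang's Dynamical Manin--Mumford Conjecture and a conjecture of Zhong hold for all regular polynomial skew products. Marked points over a curve that are simultaneously preperiodic infinitely often are dynamically related.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Asking a point of an $N$-dimensional dynamical system to be preperiodic imposes $N$ conditions. If the point and the map depend on fewer than $N$ parameters, solutions should be sparse unless the dynamics relates the coordinates. Baker and DeMarco \cite{BD11,BD13} proved the first results of this kind, for marked points in one-parameter families of polynomials. Favre and Gauthier \cite{FG22} extended them to arbitrary parameter curves over number fields. For a fixed split map of $(\P^1)^N$, the corresponding statement is the Dynamical Manin--Mumford theorem of Ghioca, Nguyen and Ye \cite{GNY19}. Very recently, Ji and Xie \cite{JX26} treated families of split maps with non-exceptional factors over a base of any dimension, and deduced the dynamical Andr\'e--Oort conjecture.

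Much less is known for maps that are not products. Dujardin, Favre and Ruggiero \cite{DFR} proved the Dynamical Manin--Mumford Conjecture for a regular polynomial endomorphism of the plane and a curve having a point at infinity that is not eventually superattracting. Gauthier and Taflin \cite{GT26} obtained sparsity and uniformity theorems for general endomorphisms.

Families of plane skew products were taken up by Noytaptim and Zhong \cite{NZ26}. They classified the special loci in the quadratic moduli space. They also showed that a marked point over $\A^1$ with infinitely many preperiodic parameters has its orbit in a curve, provided that its coordinates satisfy certain degree inequalities. Their aim was the conjecture of DeMarco and Mavraki recalled below. In this article we prove that conjecture for all regular polynomial skew products, in every dimension and over every base.

\subsection{The DeMarco--Mavraki Conjecture}
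Let $S$ be a smooth irreducible complex quasi-projective variety. Let $\Phi$ be an algebraic family of endomorphisms of $\P^N$ of degree $d\ge2$ over $S$, with Green current $\hat T_\Phi$ on $S\times\P^N$. A subvariety is \emph{$\Phi$-special} if its generic fiber lies in a periodic subvariety $\mathbf Z$ and is preperiodic under a polarizable endomorphism of $\mathbf Z$ that commutes with an iterate of $\Phi$. For $\mathcal X\subseteq S\times\P^N$, let $r_{\Phi,\mathcal X}$ be the least relative dimension of a $\Phi$-special subvariety containing $\mathcal X$.

\begin{conj}[{\cite[Conjecture 1.1]{DM24}}]\label{conj:DM}
Let $\mathcal X\subseteq S\times\P^N$ be irreducible and flat over $S$. The $\Phi$-preperiodic points are Zariski dense in $\mathcal X$ if and only if $\hat T_\Phi^{\,r_{\Phi,\mathcal X}}\wedge[\mathcal X]\ne0$.
\end{conj}

The conjecture makes sense for any polarized family. DeMarco and Mavraki proved that non-vanishing implies density, and that $\hat T_\Phi^{\,j}\wedge[\mathcal X]=0$ for $j>r_{\Phi,\mathcal X}$ \cite[Theorem 1.5, Proposition 2.2]{DM24}.

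\subsection{Families of regular polynomial skew products}
A \emph{regular polynomial skew product} is a map
\[
(x_1,\dots,x_N)\longmapsto\bigl(f_1(x_1),f_2(x_1,x_2),\dots,f_N(x_1,\dots,x_N)\bigr)
\]
that extends to an endomorphism of $\P^N$ of degree $d\ge2$. We write $\rho(\mathcal X)$ for the dimension of the Zariski closure of the forward orbit of the generic fiber of $\mathcal X$.

\begin{thm}\label{thm:DM}
Let $\Phi$ be a family of regular polynomial skew products over $S$, or a product of such families of the same degree acting on $\P^{N_1}\times\dots\times\P^{N_m}$. Let $\mathcal X$ be an irreducible subvariety, flat over $S$. The following are equivalent:
\begin{enumerate}
\item[(a)] the $\Phi$-preperiodic points are Zariski dense in $\mathcal X$;
\item[(b)] $\hat T_\Phi^{\,\rho(\mathcal X)}\wedge[\mathcal X]\neq0$;
\item[(c)] $\hat T_\Phi^{\,r_{\Phi,\mathcal X}}\wedge[\mathcal X]\neq0$.
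\end{enumerate}
In particular, Conjecture \ref{conj:DM} holds for $\Phi$.
\end{thm}

When $S$ is a point, we obtain Zhang's conjecture in its original form.

\begin{cor}\label{cor:DMM}
Let $F$ be a regular polynomial skew product of $\P^N_\C$. Every irreducible subvariety with a Zariski dense set of preperiodic points is preperiodic.
\end{cor}

The next statement is \cite[Conjecture 5.4]{Zho25} for skew products. It was proved in \cite{NZ26} for the critical curves of quadratic maps of the plane.

\begin{cor}\label{cor:Zhong}
In Theorem \ref{thm:DM}, suppose that $\mathcal X_s$ is preperiodic for a Zariski dense set of $s\in S$. Then for every $n\ge1$, every irreducible component $\mathcal Y$ of the fiber power $\mathcal X^n$ satisfies $\hat T_{\Phi^{\times n}}^{\,r_{\Phi^{\times n},\mathcal Y}}\wedge[\mathcal Y]\ne0$.
\end{cor}

\subsection{Preperiodic parameters of marked points}
Theorem \ref{thm:DM} comes from a statement that involves neither currents nor regularity. A \emph{triangular family} of degree $d\ge 2$ over an irreducible variety $S$ is a tuple $F=(f_1,\dots,f_N)$, where $f_i\in\mathcal O(S)[x_1,\dots,x_i]$ is monic of degree $d$ in $x_i$. A \emph{marked point} is an element $P\in\mathcal O(S)^N$. Put $P_n=F^n(P)$, and let $\rho(P)$ be the dimension of the Zariski closure of $\{P_n\}$ in $\A^N$ over the function field of $S$. We say that $P$ is \emph{preperiodic on} a subvariety $V\subseteq S$ if $P_n=P_m$ on $V$ for some $n\neq m$.

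\begin{thm}\label{thm:main}
Let $F$ be a triangular family over an irreducible complex variety $S$, and let $P$ be a marked point. The irreducible subvarieties of codimension less than $\rho(P)$ on which $P$ is preperiodic all lie in one proper closed subset of $S$.
\end{thm}

\begin{cor}\label{cor:curve}
Let $S$ be a curve, and let $P^{(1)},\dots,P^{(m)}$ be marked points of a triangular family $F$. If they are simultaneously preperiodic at infinitely many parameters, then the orbit closure of $(P^{(1)},\dots,P^{(m)})$ under $F\times\dots\times F$ has dimension at most $1$.
\end{cor}

For $m=1$ and $N=2$, this removes the degree conditions from \cite[Theorem 1.7]{NZ26}. For $m=2$, it gives a dynamical relation between the two marked points, as asked for in \cite[Section 3]{NZ26}.

\begin{rmk}
For split polynomial maps without monomial or Chebyshev factors, Theorem \ref{thm:DM} is contained in \cite[Theorem 1.4]{JX26}. We do not use that result. Ji and Xie also treat rational factors and points of small height, and we make no claim about either in Theorem \ref{thm:DM}.
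\end{rmk}

\subsection{Outline of the paper}
In Section \ref{sec:heights} we show that height zero is inherited by subvarieties on which some coordinates are preperiodic. The tool is the Vandermonde estimate of Benedetto \cite{Be05} and Baker \cite{Ba06}. A geometric restriction lemma for split maps is obtained by other means in \cite[Lemma 9.1]{JX26}. In Section \ref{sec:unif} we parametrize invariant subvarieties by triangular maps, which reduces Theorem \ref{thm:main} to Zariski dense orbits.

Section \ref{sec:plane} treats plane maps over a curve. When the second coordinate escapes quickly, we follow the B\"ottcher coordinate and algebraization strategy of \cite{BD13,Xie15,FG22,NZ26}, with an invariant curve at infinity as in \cite{DFR}. Otherwise we turn equidistribution into a $\bar\partial$-equation for the moments of the fiber measures, and show that it has no solution.

Section \ref{sec:proof} contains the induction. We cut the parameter space down to curves, on each of which Section \ref{sec:plane} gives an algebraic relation. The main work is to bound the degrees of these relations. Here we use the hyperbolic set construction of Dujardin \cite{Du13} and the rescaling argument of Buff and Epstein \cite{BE09}.

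\section{Heights and preperiodic subvarieties}\label{sec:heights}

\subsection{Conventions}
The ground field is $\Qb$ or $\C$. In arithmetic statements it is $\Qb$, and Galois conjugates are taken over a number field of definition. A sequence is \emph{generic} if every proper closed subset contains only finitely many of its terms.

We freely shrink $S$, pass to a finite cover, replace $F$ by an iterate, and replace $P$ by some $P_n$. None of this affects $\rho(P)$ or the conclusion of Theorem \ref{thm:main}. In this way the orbit closure can be made geometrically irreducible and invariant.

The family is \emph{centered} if no $f_i$ has a term of degree $d-1$ in $x_i$. This can be achieved by a triangular change of coordinates. We write $P^{\le i}$ for the first $i$ coordinates of $P$. Over a periodic point of the first few coordinates, an iterate of $F$ acts on the remaining ones, and we call it the \emph{return map}.

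\subsection{Adelic line bundles}
Choose positive rational weights $w_i$ such that every monomial $\prod x_j^{e_j}$ of $f_i$ satisfies $\sum e_j/w_j\le d/w_i$. For regular maps we take all $w_i=1$. At each place $v$, put
\[
\|x\|_{i}=\max(1,|x_1|_v^{w_1},\dots,|x_i|_v^{w_i}),\qquad \hat G_{i,v}(t,x)=\lim_{n\to\infty} d^{-n}\log\|F_t^n(x)\|_i,
\]
and $G_{i,v}(t)=\hat G_{i,v}(t,P(t))$. We omit $v$ at a fixed complex place.

The first $i$ coordinates of $F$ extend to a polarized endomorphism of a weighted projective space. By \cite[Theorem 6.1.1]{YZ}, the $G_{i,v}$ are therefore the Green functions of a nef adelic divisor $\Lb_i$ on $S$. We write $L_i$ for its geometric part. The associated height is the canonical height of $P^{\le i}(t)$, and $\Lb_{i+1}-\Lb_i$ is effective. There is a nef model divisor $\overline B$, supported on the boundary of $S$, such that for all $n$ and $v$,
\begin{equation}\label{eq:green}
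\bigl|d^nG_{i,v}-\log\|P_n\|_i\bigr|\le B_v.
\end{equation}

We use the following facts on a variety of dimension $s$. A nef class $L$ is \emph{big} if $L^s>0$.
\begin{enumerate}
\item[(H1)] Intersection numbers of nef classes are non-negative. If an integrable effective adelic divisor $E$ contains a prime divisor $V$ with multiplicity at least $\kappa\geq0$, then $E\cdot\mathcal N\ge\kappa\,\mathcal N\cdot V$ for every product $\mathcal N$ of nef classes. This holds both geometrically and arithmetically, by passing to the limit from projective models \cite[\S4.1]{YZ}.
\item[(H2)] A geometric intersection number of nef classes is the mass of the product of their curvature currents \cite[Theorem 1.2]{Guo}.
\item[(H3)] If $L$ is nef and big and $M$ is nef, then $\kappa L-M$ is effective for some $\kappa>0$ \cite[\S5.2]{YZ}. So $M\cdot C\le\kappa\,L\cdot C$ for all curves $C$ not contained in a fixed proper closed subset.
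\item[(H4)] If $\Lb$ is nef and $L$ is big, then $\Lb^{s+1}=0$ if and only if there is a generic sequence whose heights tend to $0$ \cite[Theorem 5.3.3]{YZ}.
\item[(H5)] The Galois orbits of such a sequence equidistribute, at every place $v$, to the normalization of $c_1(\Lb)_v^s$ \cite[Theorem 5.4.3]{YZ}.
\end{enumerate}

We also need a fibered form of (H5). Let $\mu$ be the limit measure on $S(\C)$ in (H5), and let $F'$ be any triangular family on $S\times\A^M$. Apply (H5) to the sum of $\Lb$ and the invariant divisor of $F'$. Then generic sequences $(t_j,x_j)$ along which both heights tend to $0$ equidistribute to
\begin{equation}\label{eq:fibered}
\hat\mu=\int\mu_{F'_t}\,d\mu(t),
\end{equation}
where $\mu_{F'_t}$ is the equilibrium measure. It follows that the same holds for finite sets of points of height zero, provided that the proportion lying in any fixed proper closed subset tends to $0$. Products of currents with continuous potentials, such as $\hat\mu$, give no mass to proper subvarieties.

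\subsection{A restriction lemma}
In this subsection, $\mathcal N$ is a product of nef classes of the appropriate length. The statements hold both geometrically and arithmetically.

\begin{lem}\label{lem:restrict}
Let $V'\subset V\subseteq S$ be irreducible, with $V'$ of codimension one in $V$. Suppose that $P^{\le i-1}$ is preperiodic on $V$, and that $P^{\le i}$ is preperiodic on $V'$ but not on $V$. If $L_i\cdot\mathcal N\cdot V=0$, then $\mathcal N\cdot V'=0$.
\end{lem}

\begin{proof}
For suitable $n_0$ and $\ell$, the $i$-th coordinates $z_j\in\mathcal O(V)$ of $P_{n_0+j\ell}$ satisfy $z_{j+1}=\psi(z_j)$, where $\psi$ is monic of degree $D=d^\ell$. They are pairwise distinct. If $k=\sum k_eD^e$ in base $D$, then $\prod_e(\psi^{\circ e})^{k_e}$ is monic of degree $k$. Hence
\[
0\ne\Delta_M:=\prod_{0\le j<j'<M}(z_{j'}-z_j)=\det\Bigl(\prod_e z_{j+e}^{k_e}\Bigr)_{0\le j,k<M}.
\]
This is a sum of $M!$ terms, each a product of $O(M\log M)$ of the $z_j$. By \eqref{eq:green}, there is a number $K_M$ such that
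\[
\widehat{\operatorname{div}}(\Delta_M)+K_M\Lb_i+O(M\log M)\,\overline B
\]
is effective on $V$. The $z_j$ have only finitely many distinct restrictions to $V'$. So $\Delta_M$ vanishes along $V'$ to order at least $\epsilon M^2$, for a fixed $\epsilon>0$ and all large $M$. Now (H1) gives $\epsilon M^2\,\mathcal N\cdot V'\le O(M\log M)$, and we let $M\to\infty$.
\end{proof}

\begin{prop}\label{prop:chain}
Suppose that $P^{\le j}$ is preperiodic on an irreducible $Y\subseteq S$. There are indices $i_1<\dots<i_k\le j$ and an irreducible $V\supseteq Y$ of codimension $k$ such that $P^{\le j}$ is preperiodic on $V$, and
\[
\mathcal N\cdot V>0\ \Longrightarrow\ L_{i_1}\cdots L_{i_k}\cdot\mathcal N>0 .
\]
\end{prop}

\begin{proof}
Start with $V=S$. Let $i\le j$ be least such that $P^{\le i}$ is not preperiodic on $V$. With notation as above, some nonzero difference of two of the $z$'s vanishes on $Y$. Replace $V$ by a component of its zero set containing $Y$, apply Lemma \ref{lem:restrict}, and repeat.
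\end{proof}

\section{Invariant subvarieties of triangular maps}\label{sec:unif}

The goal of this section is the following reduction.

\begin{prop}\label{prop:reduce}
It suffices to prove Theorem \ref{thm:main} over $\Qb$, for marked points with Zariski dense orbit.
\end{prop}

\subsection{Technical lemmas}

\begin{lem}\label{lem:fibers}
Let $\pi:\Gamma\to Y$ be a morphism commuting with finite endomorphisms of $\Gamma$ and $Y$. Suppose that $\Gamma$ is irreducible and that the generic nonempty fiber has dimension $e$. There is a dense open $\Gamma^\circ\subseteq\Gamma$ such that, for every geometric point $p$ of $\Gamma^\circ$ with $\pi(p)$ preperiodic, the orbit closure of $p$ has dimension at most $e$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is normal. Call its endomorphism $F$, and let $\Gamma^\circ$ be the set where the local fiber dimension of $\pi$ is $e$. By going down, a fiber component through $F(p)$ is the image of an irreducible variety through $p$. That variety has the same dimension and lies in a fiber of $\pi$. So $F(\Gamma^\circ)\subseteq\Gamma^\circ$, and the orbit of $p$ lies in finitely many fibers of $\pi|_{\Gamma^\circ}$.
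\end{proof}

Let $k$ be algebraically closed of characteristic zero. A \emph{$\sigma$-field} is an extension of $k$ with a $k$-endomorphism $\sigma$. It is \emph{standard} if it is $k(u_1,\dots,u_r)$, with $\sigma$ the pull-back by a triangular map of degree $d$. In the next three lemmas we allow $\sigma$ to be replaced by a power.

Suppose that $\sigma(z)=p(z)$ is monic of degree $d$ in $z$. Its B\"ottcher series is $\varphi_p=\lim(\sigma^nz)^{1/d^n}=z+O(1)$, and it satisfies $\sigma\varphi_p=\varphi_p^d$. A Laurent series $\Psi$ in $1/z$ with $\sigma\Psi=\Psi^d$ is determined by its leading term, as one sees from the first nonconstant term of the quotient of two solutions.

\begin{lem}\label{lem:clear}
Let $E$ be standard. Extend $\sigma$ to $E(z)$ by $\sigma z=p(z)$, where $p\in E[z]$ is monic of degree $d$. Suppose that the coefficients of $p$ and all their images under powers of $\sigma$ lie in one finitely generated $k$-algebra. Then $E(z)$ is standard.
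\end{lem}

\begin{proof}
Let $\sigma=g^*$ on $E=k(\A^r)$. The poles of all these functions form a finite set of prime divisors, stable under $g^{-1}$. As $g$ is finite and surjective, $g^{-1}$ permutes this set. After iterating, the equation $U$ of each divisor satisfies $\sigma U=\kappa U^e$. For the lexicographic order with $u_r>\dots>u_1$, the map $\sigma$ raises leading monomials to the power $d$ and preserves leading coefficients. So we can normalize to get $\sigma U=U^d$. Multiplying $z$ by a high power of the product of these equations clears the denominators of $p$ and keeps it monic.
\end{proof}

\begin{lem}\label{lem:finite}
A finite $\sigma$-extension $E$ of a standard field embeds in a standard field of the same transcendence degree.
\end{lem}

\begin{proof}
We use induction on the transcendence degree. Write the standard field as $E_1(x)$, with $E_1=k(u_1,\dots,u_{r-1})$ and $\sigma x=f(x)$. Extend $\sigma$ to $\overline E$, and put $\Omega=\overline{E_1}$. Then $\Omega E$ is the function field of a curve $Y$ over $\Omega$, and $\sigma$ defines a map $Y\to Y^\sigma$ of degree $d$.

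Let $Y$ have genus $\gamma$, and let $x$ have $n$ poles. These poles form the full preimage of the $n$ poles on $Y^\sigma$, so they are totally ramified. Riemann--Hurwitz gives $2\gamma-2+n\le0$. Thus $\gamma=0$ and $n\le2$.

After passing to $\sigma^2$, we can write $\Omega E=\Omega(z)$ and $x=X(z)$, where $X$ is a monic polynomial or Laurent polynomial of some degree $e\ge1$. Then $\sigma z=p(z)$ is a polynomial whose leading coefficient is an $e$-th root of unity. Rescale $z$ by a constant in $k$ to make $p$ monic. If $n=2$, then $p=z^d$. If $n=1$, translate $z$ to make $p$ centered.

Let $R$ be the $k$-algebra generated by the $u_i$ and the coefficients of $X$. In the case $n=1$, uniqueness gives $\varphi_f(X(z))=\kappa\varphi_p^e$ with $\kappa\in k^*$, so $\varphi_p$ has coefficients in $R$. Since $p$ is centered, $\sigma^jz$ is the polynomial part of $\varphi_p^{d^j}$, and so lies in $R[z]$. Expanding $\sigma^{j+1}z$ in powers of the monic polynomial $\sigma^jz$ shows that $\sigma^j$ maps the coefficients of $p$ into $R$. This last property is trivial when $n=2$.

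Let $E_2$ be the algebraic closure of $E_1$ in $E(z)$. Then $E(z)=E_2(z)$ and $R\subseteq E_2$. Hence $E(z)$ and $E_2$ are $\sigma$-stable. By induction $E_2$ embeds in a standard field $E'$, and $E'(z)$ is standard by Lemma \ref{lem:clear}.
\end{proof}

\begin{lem}\label{lem:unif}
Let $Y\subseteq\A^N_k$ be irreducible and invariant under a triangular map. Then $k(Y)$ embeds in a standard field of transcendence degree $\dim Y$.
\end{lem}

\begin{proof}
Let $Y'$ be the closure of the projection of $Y$ to $\A^{N-1}$. By induction on $N$, the field $k(Y')$ embeds in a standard field $E'$ of transcendence degree $\dim Y'$. If $Y=Y'\times\A^1$, apply Lemma \ref{lem:clear}, using the algebra $k[Y']$. Otherwise $k(Y)\otimes_{k(Y')}E'$ is a finite product of finite extensions of $E'$. A power of $\sigma$ acts on one of the factors, and Lemma \ref{lem:finite} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduce}}
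A complex family is a base change of the generic fiber of a family over $\mathcal S\to\mathcal T$, with $\mathcal S$ and $\mathcal T$ defined over $\Qb$. The components of $\{P_n=P_m\}$ in $S$ spread out to subvarieties of $\mathcal S$ of the same codimension, and $\rho(P)$ is unchanged. So we may work over $\Qb$.

Let $k=\overline{\Qb(S)}$, and assume that the orbit closure $Y$ is irreducible and invariant, of dimension $\rho$. Lemma \ref{lem:unif} gives a triangular map of $\A^\rho_k$ and an equivariant dominant rational map $\A^\rho\dashrightarrow Y$. Spread out the closure of its graph to $\Gamma\subseteq S\times\A^\rho\times\A^N$, and apply Lemma \ref{lem:fibers} to $\Gamma\to S\times\A^N$, with $e=0$.

Some $P_n$ lifts to a point $(\tilde P,P_n)$ of $\Gamma^\circ$ over $k$, and the orbit of $\tilde P$ is dense in $\A^\rho$. After passing to a cover and shrinking $S$, the point $\tilde P$ is preperiodic on every subvariety on which $P$ is. So the theorem for $\tilde P$ implies the theorem for $P$. \qed

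\section{One-parameter families of plane skew products}\label{sec:plane}

\begin{thm}\label{thm:plane}
Let $F=(f(x),q(x,y))$ be a centered triangular family over a curve $S$ defined over $\Qb$, and let $P=(a,b)$. Suppose that $\deg L_1>0$, and that the canonical height of $P$ tends to $0$ along a sequence of distinct parameters. Then $\rho(P)\le1$.
\end{thm}

\subsection{Moments of the fibers}\label{ss:moments}
For later use we allow additional variables $x'$ before $x$. Thus $F=(g(x'),f(x',x),q(x',x,y))$ is centered, and $\sigma=g^*$ acts on coefficients. Write
\[
q=y^d+\sum_{j=2}^dc_jy^{d-j},\qquad \alpha=\max_j\frac{\deg_xc_j}{j},\qquad h(w)=w^d+\sum_{j=2}^d\gamma_jw^{d-j},
\]
where $\gamma_j$ is the coefficient of $x^{\alpha j}$ in $c_j$. If $q=y^d$, put $\alpha=0$. If $q\ne y^d$, then $h\neq w^d$. Let $m$ be the denominator of $\alpha$. Let $q^{(n)}$ be the last coordinate of $F^n$, and let $h^{(n)}=h^{\sigma^{n-1}}\circ\dots\circ h$.

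For $d^n>k$, let $M_k$ be the average of $y^k$ over the roots of $q^{(n)}=y_0$. By Newton's identities, it is a polynomial in $(x',x)$ that is independent of $y_0$, and hence of $n$. Moreover $\deg_xM_k\le\alpha k$. The coefficient of $x^{\alpha k}$ is the corresponding average for $h^{(n)}$, which is zero unless $m\mid k$. Let $A_k$ be the coefficient of $x^{\alpha mk}$ in $M_{mk}$.

An integral against an equilibrium measure is unchanged when the integrand is averaged over preimages. So the measure \eqref{eq:fibered} for $F$ satisfies, for every test function $\chi$,
\begin{equation}\label{eq:mom1}
\int\chi(t,x',x)\,(y^k-M_k)\,d\hat\mu=0 .
\end{equation}
For the family with two copies $y_1,y_2$ of the last variable, the same argument gives
\begin{equation}\label{eq:mom2}
\int\chi(t)\,(y_1^k-M_k)\,\overline{(y_2^k-M_k)}\,d\hat\mu=0 .
\end{equation}

\begin{lem}\label{lem:hankel}
If $q\ne y^d$, some $3\times3$ minor of the matrix $(A_{i+j})_{i,j\ge0}$ is not identically zero.
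\end{lem}

\begin{proof}
Otherwise $(A_k)$ satisfies a linear recurrence, and
\[
\omega=\sum_{k\ge0}A_kw^{-mk-1}dw=\lim_{n\to\infty}d^{-n}\,\frac{dh^{(n)}}{h^{(n)}}
\]
is a rational form. It satisfies $h^*\omega^\sigma=d\cdot\omega$. The forms $\omega$ and $\omega^\sigma$ have the same number $e$ of finite poles, and $e\ge1$ by the residue theorem. The poles of $\omega$ are the preimages of those of $\omega^\sigma$, so $e\ge de-(d-1)$. Thus $e=1$, and $h=(w-w_0)^d+\sigma(w_0)$, where $w_0$ is the pole. Since $h$ is centered, $h=w^d$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}}
Write $P_n=(a_n,b_n)$. At each place, put
\begin{equation}\label{eq:GaGb}
G_a=\lim d^{-n}\log^+|a_n|,\qquad G_b=\lim d^{-n}\log\max(1,|a_n|^\alpha,|b_n|).
\end{equation}
Then $G_b\ge\alpha G_a$. For rational $\lambda>\alpha$, the function $\max(G_b,\lambda G_a)$ is the Green function $G_2$ for the weights $(\lambda,1)$. By (H5), its Laplacian is a multiple of $\mu=dd^cG_a$. Letting $\lambda\to\alpha$ shows that the same holds for $G_b$. Local heights are non-negative and continuous, so (H5) also gives $G_a=G_b=0$ on $\Supp\mu$. We deduce:
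\begin{itemize}
\item[($*$)] At every place, $G_b/G_a$ is constant on each connected open set on which $G_a>0$.
\end{itemize}
Indeed, $G_a$, $G_b$ and $\max(G_b,\lambda G_a)$ are all harmonic there, so $G_b-\lambda G_a$ cannot change sign.

Let $p$ be a puncture of $S$, with local coordinate $\tau$. Define $\lambda_p(a)$ and $\lambda_p(b)$ by \eqref{eq:GaGb}, with $\log|\cdot|=-\ord_p$. By \eqref{eq:green}, $G_a=(\lambda_p(a)+o(1))\log|\tau|^{-1}$ near $p$ at every place, and likewise for $G_b$. There are three cases.

\medskip\noindent\textbf{Case I: at some puncture $p$, $\lambda_p(a)>0$ and $c:=\lambda_p(b)/\lambda_p(a)>\alpha$.}
Replace $P$ by an iterate, so that the leading terms of $f$ and $q$ dominate along the orbit at $p$. Then there is $\epsilon>0$ such that, on a small punctured disc at each place,
\[
|a_{n+1}/a_n^d-1|,\ |b_{n+1}/b_n^d-1|\le|\tau|^{\epsilon d^n}\qquad(n\ge0).
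\]
In particular $c=k/l$ is rational. The function $\psi_n=b_n^l/a_n^k$ is regular and nonzero at $p$, and
\[
lG_b-kG_a=d^{-n}\log|\psi_n|+O(|\tau|^{\epsilon d^n}).
\]
The left side vanishes by $(*)$. So $|\psi_0(p)|_v=1$ for all $v$, and $\psi_0(p)$ is a root of unity. At a complex place we also get $\ord_p(\psi_n-\psi_n(p))\ge\epsilon d^n$.

In the coordinates $s=x^{-1/l}$ and $w=ys^k$, the map becomes
\[
(s,w)\longmapsto\bigl(s^d(1+O(s)),\ w^d+O(s)\bigr),
\]
with coefficients in $\Qb(S)$. Let $(s_n,w_n)$ be the orbit, viewed in the field of Puiseux series in $\tau$. After iterating, we have shown that $w_n\to\theta$, where $\theta$ is a root of unity with $\theta^d=\theta$. The derivative of $w^d$ at $\theta$ is $d$. So a recursion on coefficients gives an invariant formal curve $w=\Gamma(s)\in\Qb(S)[[s]]$ with $\Gamma(0)=\theta$.

Let $\Gamma_K$ be the truncation of $\Gamma$ at order $K$, and let $\varepsilon_n=w_n-\Gamma_K(s_n)$. Then $\varepsilon_n\to0$ and $\varepsilon_{n+1}=(d+o(1))\varepsilon_n+O(s_n^K)$. As $d$ is a unit in the valuation ring, this forces $\varepsilon_n=O(s_n^K)$.

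For large $\delta$, linear algebra gives a nonzero $R\in\Qb(S)[x,y]$ of degree at most $\delta$ with $R(s^{-l},s^{-k}\Gamma(s))=O(s^{\delta^2/3})$. So $R(a_n,b_n)$ vanishes at $p$ to order at least $\delta^2d^n\lambda_p(a)/(3l)-O(1)$. It has at most $C\delta d^n+O(1)$ poles, with $C$ independent of $\delta$. Taking $\delta$ large, we get $R(a_n,b_n)=0$ for all large $n$.

\medskip\noindent\textbf{Case II: at some puncture $p$, $\lambda_p(a)=0<\lambda_p(b)$.}
Work at a complex place. Near $p$ we have $G_b>0$, so $G_a$ is harmonic there. By $(*)$ and the minimum principle, $G_a\equiv0$ near $p$.

Let $U$ be the component of $S(\C)\setminus\Supp\mu$ adjacent to $p$. Choose $\kappa$ so that $\eta=G_b-\kappa G_a$ is harmonic on $S(\C)$. Then $\eta>0$ on $U$ and $\eta=0$ on $\Supp\mu$. Since $G_a=0$ on $U$, the set $U$ is not dense, so $\partial U$ is uncountable. Near a point of $\partial U$ at which $d\eta\ne0$, the support of $\mu$ is therefore exactly the smooth arc $\{\eta=0\}$.

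By \cite[Theorem A]{FG22}, if the bifurcation locus of a marked point in a family of polynomials over a disc is a smooth arc, then all these polynomials are conjugate to $x^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Only finitely many such polynomials are monic and centered, so $f$ is constant. Its filled Julia set contains the open set $a(U)$. Hence $f=x^d$, and $|a|<1$ near $p$.

Take an integer $k\ge\alpha$, and use the coordinates $(1/x,y/x^k)$. We obtain a triangular family that satisfies the hypotheses of the theorem, with $\tilde\alpha\le k$ and marked point $(\tilde a,\tilde b)$. We have $\lambda_p(\tilde b)\ge\lambda_p(b)+k\lambda_p(\tilde a)$. Also $G_{\tilde a}>0$ near $p$, so the first paragraph of this case shows that $\lambda_p(\tilde a)>0$. Case I now applies.

\medskip\noindent\textbf{Case III: $\lambda_p(b)=\alpha\lambda_p(a)$ at all punctures.}
Work at a complex place. Comparing masses gives $dd^cG_b=\alpha\mu$. So $G_b-\alpha G_a\ge0$ is harmonic and vanishes on $\Supp\mu$, and hence it is zero. If $q=y^d$, then $b$ is a constant of height zero and we are done. Assume that $q\ne y^d$. By \eqref{eq:green}, locally uniformly on $S(\C)$,
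\begin{equation}\label{eq:bounded}
|b_n|\le C\max(1,|a_n|)^\alpha .
\end{equation}

Suppose that the orbit is dense. Restrict $n$ to a sequence along which $P_n$ is generic in $\A^2$ over $\Qb(S)$. Choose $t_n$ far enough out in the small sequence. Then $(t_n,P_n(t_n))$ is generic, its height tends to $0$, and its Galois orbit approximates the normalization of $(\mathrm{id},P_n)_*\mu$. By \eqref{eq:fibered},
\begin{equation}\label{eq:graphs}
(\mathrm{id},P_n)_*\mu\longrightarrow\int\mu_{F_t}\,d\mu(t).
\end{equation}

Fix a small coordinate disc $\D$ meeting $\Supp\mu$. We will twice use the estimate, obtained by integration by parts,
\begin{equation}\label{eq:energy}
\|\nabla v\|_{L^2(\D)}^2\le C\,\|v\|_\infty\bigl(\|v\|_\infty+\|\Delta v\|\bigr).
\end{equation}
Here $v$ is a difference of continuous subharmonic functions, and the supremum and the mass are taken on a slightly larger disc.

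\smallskip\noindent\emph{Claim.} Along a subsequence, for every $k$ and every test $(1,1)$-form $\beta$ on $\C$,
\begin{equation}\label{eq:claim}
d^{-n}\,b_n^k\,a_n^*\beta\longrightarrow\Bigl(\int_\C M_k(t,x)\,\beta(x)\Bigr)\mu\quad\text{on }\D .
\end{equation}

Consider the currents $\Sigma^k_n=d^{-n}(\mathrm{id},a_n)_*(b_n^k[\D])$ on $\D\times\C$. The potentials $d^{-n}\log|a_n(t)-x|$ of $\Sigma_n^0$ converge to $G_a(t)$ in $L^1_{\rm loc}$. So $\Sigma^0_n$ converges to $\Sigma^0=\int[\{t\}\times\C]\,d\mu(t)$. By \eqref{eq:bounded} and Cauchy--Schwarz, a subsequence of $\Sigma_n^k$ converges to $\widetilde M_k\Sigma^0$, where $|\widetilde M_k(t,x)|\le C(1+|x|)^{\alpha k}$. These currents are $\bar\partial$-closed, so $\widetilde M_k(t,\cdot)$ is a polynomial for $\mu$-almost every $t$. We must show that it equals $M_k(t,\cdot)$.

Let $G(t,x)$ be the Green function of $f_t$, so that $G(t,a_n)=d^nG_a$. Let $G_\epsilon$ be smooth and plurisubharmonic, with $|G-G_\epsilon|\le\epsilon$. Put $v=(G-G_\epsilon)(t,a_n)$. By \eqref{eq:energy}, $\|\nabla v\|_2^2=O(\epsilon d^n)$. For a test function $\chi(t,x)$, the mass bound on $\Sigma^0_n$ gives $\|\nabla\chi(t,a_n)\|_2^2=O(d^n)$. Since $b_n$ is holomorphic, one integration by parts yields
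\[
\int\chi(t,a_n)\,b_n^k\,d\mu=\langle\Sigma_n^k,\chi\,dd^cG_\epsilon\rangle+O(\sqrt\epsilon).
\]
Let $n\to\infty$ and then $\epsilon\to0$. By \eqref{eq:graphs} and \eqref{eq:mom1}, we get
\[
\iint\chi\,(M_k-\widetilde M_k)\,d\mu_{f_t}\,d\mu=0 .
\]
As $\mu_{f_t}$ has infinite support, the claim follows.

\smallskip
Let $\ell(x)$ be a smooth function that vanishes for $|x|\le1$ and equals $\log|x|$ for large $|x|$. By \eqref{eq:energy}, $d^{-n}\partial(\ell\circ a_n)\to\partial G_a$ in $L^2(\D)$. By \eqref{eq:bounded}, the functions $u_n=b_n^m/a_n^{\alpha m}$ are uniformly bounded where $|a_n|\ge1$. So a subsequence converges on $\{G_a>0\}$ to a bounded holomorphic function $u$. Since $\partial G_a=0$ almost everywhere on $\{G_a=0\}$,
\[
d^{-n}u_n^k\,\partial(\ell\circ a_n)\longrightarrow u^k\,\partial G_a\quad\text{in }L^1(\D).
\]
Apply $\bar\partial$, and use \eqref{eq:claim} with exponent $mk$ and $\beta=x^{-\alpha mk}dd^c\ell$. Taking $\ell$ radial, integration against $\beta$ extracts the coefficient of $x^{\alpha mk}$. We obtain $\bar\partial(u^k\partial G_a)=A_k\,\bar\partial\partial G_a$. So, with $\omega=\partial G_a/\partial t$, each function
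\[
\eta_k=(u^k-A_k)\,\omega,
\]
extended by zero on $\{G_a=0\}$, agrees almost everywhere with a holomorphic function on $\D$. Note that $\omega\ne0$ almost everywhere on $\{G_a>0\}$.

If all the $\eta_k$ vanish, then $A_k=u^k$, contradicting Lemma \ref{lem:hankel}. So some $\eta_k$ is nonzero, and $\{G_a=0\}\cap\D$ has area zero. Let $\mathcal M$ be the field of meromorphic functions on $\D$. The function $\omega$ is not almost everywhere equal to an element of $\mathcal M$, because $G_a$ is continuous and not harmonic. The element $s=1/\omega$ satisfies
\[
(A_1+\eta_1s)^k=A_k+\eta_ks\qquad(k\ge0).
\]
As $1$ and $s$ are independent over $\mathcal M$, it follows that $\eta_1\ne0$. The case $k=2$ then shows that $\mathcal M+\mathcal Ms$ is a two-dimensional algebra. The $A_k$ are the first coordinates of the powers of one of its elements, so they satisfy a linear recurrence of order two. This again contradicts Lemma \ref{lem:hankel}. \qed

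\section{Parameter spaces of arbitrary dimension}\label{sec:proof}

We now prove Theorem \ref{thm:main} over $\Qb$, for dense orbits. Call a variable $x_i$ \emph{free} if $f_i=x_i^d$ and $x_i$ occurs in no other $f_j$. Suppose that there is a counterexample, and take one for which the number $\nu$ of non-free variables is minimal.

If $\nu=0$, then the closure of $P(S)$ in $\Gm^N$ has dense torsion points. By Laurent's theorem \cite{La84} it is a torsion coset, and as the orbit is dense it is all of $\Gm^N$. The general fibers of $P$ then have codimension $N$, so this is no counterexample. Thus $\nu\ge1$.

\subsection{Reductions}
Center $F$, and put the free variables first. Multiplying $S$ by an affine space if necessary, assume that $e=\dim S-N+1\ge0$. We have a Zariski dense family of subvarieties $V$ of dimension at least $e$ on which $P$ is preperiodic. Among the coordinates of an affine embedding of $S$, some $e$-tuple $u$ is dominant on each member of a dense subfamily. In the spirit of Moriwaki's polarizations \cite{Mo00}, add $e$ free variables marked by $u$. The preperiodic parameters of $(u,P)$ are Zariski dense.

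The orbit of $(u,P)$ is dense too. Otherwise, apply Lemma \ref{lem:fibers} to the projection of its closure onto $S\times\A^N$. At the generic point of a general $V$, the orbit of $u$ would then lie in a proper subvariety of $\A^e$. This is impossible, because the coordinates of $u$ are algebraically independent there.

So we may assume that $\dim S=r$, that $N=r+1$, and that the preperiodic parameters are dense. Clearly $r\ge1$. Use the notation of \S\ref{ss:moments}, and write
\[
P_n=(a'_n,a_n,b_n),\qquad T=S\times\A^{r-1}.
\]
The last variable is not free, so $q\ne y^d$.

Suppose that $\varphi_f^{-1}(z)=z+\gamma/z$ with $\gamma\neq0$. Substitute $x=z+\gamma/z$, and replace $y$ by $z^ky$ for large $k$. This gives a new counterexample with $f=z^d$, and does not increase $\nu$. So we may assume that \emph{either $f=x^d$, or $\varphi_f^{-1}$ is of the form $z+\gamma/z$ only over a proper closed subset $W_1\subset T$}. If $f=x^d$, put $W_1=\emptyset$.

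By minimality, the theorem holds for $(a',a)$. So a general preperiodic parameter lies on no curve on which $(a',a)$ is preperiodic. Proposition \ref{prop:chain} and (H4) give
\begin{equation}\label{eq:big}
L_1\cdots L_r>0,\qquad \Lb_N^{\,r+1}=0 .
\end{equation}
In particular $L_r$ is big. By Theorem \ref{thm:plane}, $r\ge2$.

If $\nu=1$, we make one more choice. In this case $F$ is split, and each coordinate has its own class. Call these $N_1,\dots,N_r$ for the free variables, and $N_b$ for $b$. For an ample $H$, Proposition \ref{prop:chain} gives $N_b\cdot H^{r-1}>0$. Since $\sum N_i$ is big and $N_i^2=0$, some product $N_b\prod_{j\ne i}N_j$ is positive. Reorder the free variables so that $i=r$. By (H3), after shrinking $S$, the point $(a',b)$ is preperiodic on no curve. We also arrange that $q_t\ne y^d$ for all $t$.

\subsection{Fiber curves}
A \emph{fiber curve} is an irreducible curve $C\subset S$ on which $a'$ is preperiodic. By minimality, we can shrink $S$ so that $a'$ is preperiodic on no surface. Fiber curves are then defined over $\Qb$. By (H3), we can also assume that $0<L_N\cdot C\le\kappa\,L_r\cdot C$ for all curves. By Proposition \ref{prop:chain} and \eqref{eq:big}, $\Lb_N^2\cdot C=0$ for every fiber curve.

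By (H4), Theorem \ref{thm:plane} applies to the return map over $C$. We obtain irreducible non-vertical curves $Z_n$ over $\overline{\Qb(C)}$, in the $(x,y)$-planes over the points $a'_n$, such that
\[
P_n\in Z_n,\qquad F(Z_n)=Z_{n+1},\qquad (Z_n)\text{ is eventually periodic}.
\]
For small $n$, take a component of a preimage. Call an affine curve \emph{parabolic} if its normalization is $\A^1$ or $\Gm$, and \emph{hyperbolic} otherwise. Images of parabolic curves are parabolic. Periodic curves are parabolic, by Riemann--Hurwitz as in Lemma \ref{lem:finite}.

Call $C$ \emph{admissible} if, over the generic point of $C$, the cycle of $a'$ avoids $W_1$. Suppose that a periodic $Z_n$ has normalization $\Gm$. Choose a coordinate $z$ on it such that an iterate acts by $z\mapsto z^D$, and such that $x=X(z)$ has a pole at $\infty$, of order $e$. Then $X=\varphi_f^{-1}(\kappa z^e)$ for a constant $\kappa$, so $X$ is a Laurent polynomial in $z^e$. By symmetry, a pole at $0$ must also have order $e$. Hence $\varphi_f^{-1}$ has the form $z+\gamma/z$. For admissible $C$ this forces $f=x^d$, and $z=0$ is the only point over $x=0$.

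In that situation, suppose that $|y|\asymp|x|^{-c_0}$ at $z=0$, with $c_0>0$. Counting the poles of $b_n$ at the zeros of $a$ gives $L_N\cdot C\ge w_Nc_0\deg(a|_C)$. Since $L_r\cdot C=w_r\deg(a|_C)$, the number $c_0$ is bounded independently of $C$. So when $f=x^d$, we replace $y$ by $x^ky$ for a fixed large $k$.

After this change, for every admissible $C$, all the $Z_n$ are finite over the $x$-line, and the periodic ones have one branch at infinity. Let $c(C)$ be the maximum of $\alpha$ and the order of growth of $y$ in $x$ along a branch of $Z_n$ at infinity. It is preserved by $F$, so it depends neither on $n$ nor on the branch. Conjugate curves have the same value.

If $\nu=1$, then $c(C)>\alpha$. It suffices to check this before the change of variable, when $\alpha=0$. The function $y$ is nonconstant on a periodic $Z_n$, since $b$ is not preperiodic on $C$. If it had no pole over $x=\infty$, it would be a polynomial in $1/z$. Then $\varphi_q^{-1}$ would be a polynomial, and $q=y^d$ on $C$, which we excluded.

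On the set of $t\in S(\C)$ at which $a'(t)$ has bounded orbit, the limits \eqref{eq:GaGb} converge locally uniformly, with error $O(d^{-n})$. So $G_a$ and $G_b$ are continuous on this set. Since the orbit lies on finitely many curves $Z_n$, for every admissible $C$ we have
\begin{equation}\label{eq:slope}
G_b=c(C)\,G_a\quad\text{on }C(\C).
\end{equation}

\subsection{Repelling parameters}
Every proper closed subset of $T$ lies in a set
\[
W=\{R_0R_1\cdots R_{r-1}=0\},\qquad 0\neq R_j\in\mathcal O(S)[x_1,\dots,x_j],
\]
where $R_{j-1}$ is divisible by the leading coefficient of $R_j$ in $x_j$. We only use sets $W\supseteq W_1$ of this form, and we shrink $S$ so that $R_0$ is a unit. We will need the following standard fact.
\begin{itemize}
\item[($**$)] The measure $dd^c_{x_j}\hat G_j(t,x_1,\dots,x_{j-1},\cdot)$ varies continuously with the base point. Over a preperiodic base point, its support is the pull-back of the Julia set of the return map.
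\end{itemize}

\begin{defn}
A parameter $t\in S(\C)$ is \emph{good} for $W$ if some $a'_n(t)$ is a repelling periodic point $p(t)$ of $g_t$ whose cycle avoids $W$, and $s\mapsto a'_n(s)-p(s)$ is a submersion at $t$. The zero set of this map is then a smooth germ $\Delta_t$, contained in an admissible fiber curve $C_t$. We call $t$ \emph{active} if $G_a$ is not harmonic on the germ $\Delta_t$.
\end{defn}

\begin{lem}\label{lem:good}
Let $\Lambda\subseteq S(\C)$ be a complex submanifold on which $dd^cG_1\wedge\dots\wedge dd^cG_{r-1}\ne0$. Then $\Lambda$ contains a good parameter $t$ with $\Delta_t$ transverse to $\Lambda$. Moreover, $S$ contains an active good parameter.
\end{lem}

\begin{proof}
We apply the argument of \cite{Du13} one coordinate at a time. Suppose that on $\Lambda$ the first $i-1$ coordinates land on a repelling cycle along which $R_0\cdots R_{i-1}\neq0$. Suppose also that $dd^cG_i\wedge\Theta\ne0$ on $\Lambda$, where $\Theta$ is the product of the remaining factors. On $\Lambda$, the function $G_i$ is a multiple of the escape rate of a marked point $z$ under the return polynomial $\psi$.

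Shrink $\Lambda$ to a ball about a point of the support. Take an expanding Cantor set $E$ of an iterate of $\psi$, conjugate to a full shift and moving holomorphically over $\Lambda$. Choose in it a periodic point $p$ along whose whole cycle $R_i\ne0$. A Bernoulli measure $\mathfrak m$ on $E$ has locally bounded potential, so
\[
(\deg\psi)^{-j}\int\log|\psi^{\circ j}(z)-e|\,d\mathfrak m(e)
\]
converges locally uniformly to the escape rate. Hence $[\psi^{\circ j}(z)=e]\wedge\Theta\ne0$ for some $j$ and some $e\in E$.

The support of this current contains a smooth point of the reduced hypersurface. Near that point, $\psi^{\circ j}(z)-e=\tau^k$ for a coordinate $\tau$. Let $e'\in E\setminus\{e\}$ be a preimage of $p$ close to $e$. The function $e'-e$ is small and has no zeros. So $\psi^{\circ j}(z)=e'$, that is $\tau^k=e'-e$, defines $k$ smooth reduced hypersurfaces. By continuity, $\Theta\ne0$ on one of them. Take it as the new $\Lambda$.

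For the last assertion, start with $\Lambda=S$ and include the factor $dd^cG_r$ in $\Theta$. This is allowed by \eqref{eq:big} and (H2).
\end{proof}

\begin{lem}\label{lem:slope}
The number $c(C_t)$ is the same for all active good parameters $t$.
\end{lem}

\begin{proof}
Given two such parameters, move them along their germs to algebraic good parameters $t,t'$ at which $G_a>0$. Choose an irreducible hypersurface $S_0$ over $\Qb$ that passes through $t$ and $t'$, and is smooth and transverse to the germs there. Let $\varpi=dd^cG_1\wedge\dots\wedge dd^cG_{r-1}$ on $S_0$.

We claim that $t\in\Supp\varpi$. Let $\psi_s$ be the local inverse of $g_s^\ell$ fixing $p(s)$, where $\ell$ is the period. It is defined on a small ball $\mathbb B$ about $p(t)$. Near $t$, the sets
\[
\{(s,z)\in S_0\times\mathbb B:\ a'_n(s)=\psi_s^j(z)\}
\]
are graphs over $\mathbb B$ that converge to $\{t\}\times\mathbb B$. They lie in the graphs of $a'_{n+j\ell}$. The current $dd^c\hat G_1\wedge\dots\wedge dd^c\hat G_{r-1}$ has positive mass on $\{t\}\times\mathbb B$, by $(**)$ and induction on the coordinates. Its potentials are continuous, so it has positive mass on these sets for large $j$. This proves the claim, and likewise $t'\in\Supp\varpi$.

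By (H2), $L_1+\dots+L_{r-1}$ is big on $S_0$. Apply Lemma \ref{lem:good} to Zariski open subsets of $S_0$ to get a generic sequence of good parameters $s_j\in S_0$. They are algebraic, by transversality. By (H5), their conjugates accumulate at both $t$ and $t'$. By \eqref{eq:slope} and continuity, $c(C_t)=\lim c(C_{s_j})=c(C_{t'})$.
\end{proof}

From now on, $c$ denotes this common value. Enlarging $W$ does not change it.

\subsection{Technical lemmas on plane curves}
A geometric point of $T$ determines a sequence of plane maps. Let $y(x)$ be a Puiseux series at infinity, and let $(x_n,y_n)$ be the $n$-th image of $(x,y(x))$. Since $x_n=x^{d^n}(1+O(1/x))$, we can expand $y_n$ in $x_n$. Call $y$ \emph{tame} if the exponents in these expansions have bounded denominators. If all images of a curve have bounded degree, then its branches are tame.

For rational $\lambda\ge\alpha$, put $h_\lambda=h$ if $\lambda=\alpha$, and $h_\lambda(w)=w^d$ otherwise. If $y=\theta x^\lambda+o(x^\lambda)$, then $y_1=h_\lambda(\theta)x_1^\lambda+o(x_1^\lambda)$. When $\lambda>\alpha$, we always require $\theta\ne0$.

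\begin{lem}\label{lem:puiseux}
Let $y=\theta x^\lambda+o(x^\lambda)$ be tame.
\begin{enumerate}
\item[(a)] If the orbit of $\theta$ meets no critical point of the maps $h_\lambda$, then $y$ is the only tame series of this form.
\item[(b)] Over the generic point of $T$, all coefficients of $y$ are algebraic over $\Qb(T)(\theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that two such series differ at order $x^{\lambda-\beta}$, with $\beta>0$. Their $n$-th images differ at order exactly $x^{d^n\lambda-\beta}$, that is, $x_n^{\lambda-\beta/d^n}$. This contradicts tameness.

(b) Otherwise $y=y_0+\varepsilon$, where $y_0$ has coefficients algebraic over this field, and $\varepsilon=\kappa x^{\lambda-\beta}+\cdots$ with $\kappa$ transcendental and $\beta>0$. Let $e_n$ be the local degree of $h_\lambda^{(n)}$ at $\theta$. Two consecutive totally ramified steps are impossible: for $\lambda=\alpha$ they would force the centered polynomial $h$ to be $w^d$. So $e_n/d^n\to0$.

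Expand $y_n=\sum_iT_i\varepsilon^i$ by Taylor's formula at $y_0$. The order of $T_i$ in $x$ is at most $(d^n-i)\lambda$, with equality for $i=e_n$. So the leading coefficient of $\sum_{i\ge1}T_i\varepsilon^i$ is a nonconstant polynomial in $\kappa$, and its order lies between $d^n\lambda-e_n\beta$ and $d^n\lambda-\beta$. It gives the first transcendental coefficient of $y_n$. Hence the expansion in $x_n$ has a nonzero term with exponent in $[\lambda-\beta e_n/d^n,\lambda)$. This contradicts tameness.
\end{proof}

\begin{lem}\label{lem:degree}
There are $\delta$ and a proper closed $W_2\subset T$ with the following property. If $C$ is admissible, $c(C)=c$, the curve $Z_n$ is parabolic, and $a'_n|_C$ is not contained in $W_2$, then $\deg Z_n\le\delta$.
\end{lem}

\begin{proof}
It suffices to bound the degree $e$ of $Z_n$ over the $x$-line. The curve has at most two places at infinity. If $c>\alpha$ has denominator $l$, then Lemma \ref{lem:puiseux}(a), applied to conjugate branches, shows that each branch is a series in $x^{-1/l}$. So $e\le2l$.

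Let $c=\alpha$, and suppose that the lemma fails. By Montel's theorem, each fiber curve contains infinitely many parameters at which $(a',a)$ is preperiodic. Specializing at such parameters gives a generic sequence $(t_j,x'_j)$ in $T$, with $t_j$ of height zero for $\Lb_r$. Over these points we get preperiodic reduced curves $Y_j$, finite of degree $e_j\to\infty$ over the $x$-line.

The average of $y^{mk}$ over the fiber of $Y_j$ at $x$ is a polynomial $M_{mk,j}(x)$ of degree at most $\alpha mk$. Let $A_{k,j}$ be its coefficient of $x^{\alpha mk}$. Each of the two possible places at infinity contributes a geometric progression in $k$ to $A_{k,j}$. So the matrix $(A_{k+k',j})_{k,k'}$ has rank at most two.

Fix a nonzero minor as in Lemma \ref{lem:hankel}, involving only $A_0,\dots,A_K$, and let $I=\alpha mK$. Choose $x_j^{(0)},\dots,x_j^{(I)}$ preperiodic over $(t_j,x'_j)$. We do this so that the resulting sequence is generic in $T\times\A^{I+1}$, and so that $Y_j$ has $e_j$ distinct points over each $x_j^{(i)}$. All these points are preperiodic.

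For fixed $i$, consider the $e_j^2$ points $(t_j,x'_j,x_j^{(i)},y_1,y_2)$ with $y_1,y_2$ in this fiber. A fixed nonzero polynomial vanishes on a proportion $O(1/e_j)$ of them. So their conjugates equidistribute to \eqref{eq:fibered}. By \eqref{eq:mom2}, the Galois average of
\[
\chi(t_j)\,\bigl|M_{mk,j}(x_j^{(i)})-M_{mk}(t_j,x_j',x_j^{(i)})\bigr|^2
\]
tends to $0$ for every test function $\chi$.

By equidistribution in $T\times\A^{I+1}$, a fixed positive proportion of the conjugates lies in a compact set on which the $x^{(i)}$ are distinct and the minor does not vanish. So we can choose conjugates in this set along which all the differences above, for $i\le I$ and $k\le K$, tend to $0$. Lagrange interpolation gives $A_{k,j}-A_k(t_j,x'_j)\to0$ along these conjugates. This contradicts the bound on the rank.
\end{proof}

Let $\mathcal C$ be the family over $T$ of irreducible non-vertical plane curves $Z$ with $\deg F^n(Z)\le\delta$ for all $n\ge0$. Each of these conditions is closed among irreducible curves, so $\mathcal C$ is constructible. Let $\mathcal H$ be the family of irreducible hyperbolic curves whose image is a parabolic member of $\mathcal C$. These curves have bounded degree, and $\mathcal H$ is constructible too.

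\begin{lem}\label{lem:H}
There are a proper closed $W_3\subset T$ and a polynomial $R\in\mathcal O(T)[x,y]$ such that, over each point outside $W_3$, the set $\{R=0\}$ is the union of the members of $\mathcal H$.
\end{lem}

\begin{proof}
It suffices to show that the generic fiber of $\mathcal H$ is finite. If it is not, it has a member $Z$, over some extension field, that is not defined over $\overline{\Qb(T)}$. A branch $\theta x^\lambda+o(x^\lambda)$ of $Z$ is tame. By Lemma \ref{lem:puiseux}(b), $\theta$ is transcendental over $\Qb(T)$, and $Z$ is defined over $\overline{\Qb(T)(\theta)}$. Extend $\sigma$ to this field by $\sigma\theta=h_\lambda(\theta)$. The curves $Z^\sigma$ and $F(Z)$ have tame branches with the same leading term, so they coincide by Lemma \ref{lem:puiseux}(a). But the first is hyperbolic and the second is parabolic.
\end{proof}

\subsection{Bounding the time at which the curves become parabolic}
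Lemma \ref{lem:degree} bounds $\deg Z_n$ only after a time that depends on $C$. We now remove this dependence for a dense family of curves.

\begin{prop}\label{prop:dense}
After replacing $P$ by an iterate, there is a Zariski dense family of admissible fiber curves $C$ with $c(C)=c$ and $Z_0\in\mathcal C$.
\end{prop}

\begin{proof}
Let $W$ contain $W_1$, $W_2$, $W_3$ and the critical locus of $g$. Let $\mathcal F$ be the set of active good parameters $t$ such that, for all $n\ge0$,
\[
(t,a'_n(t))\notin W\qquad\text{and}\qquad R(P_n)\not\equiv0\text{ on }C_t .
\]
Every active good parameter satisfies these conditions for large $n$, because $R$ has only finitely many zeros on the periodic curves $Z_n$. So by Lemma \ref{lem:good}, after replacing $P$ by an iterate, $\mathcal F\ne\emptyset$.

Let $t\in\mathcal F$. If some $Z_n$ were hyperbolic, the last such curve would lie in $\mathcal H$ by Lemma \ref{lem:degree}, and $R(P_n)$ would vanish on $C_t$. So all the $Z_n$ are parabolic, and $Z_0\in\mathcal C$. It remains to show that the curves $C_t$ with $t\in\mathcal F$ are Zariski dense.

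\smallskip\noindent\textbf{Step I: perturbing the landing point.}
Fix $t\in\mathcal F$ and $1\le i\le r-1$. Let $a'_{n_1}(t)=p(t)$ be the repelling periodic point. Let $\psi_s$ be the local inverse on a small ball $\mathbb B$, as in Lemma \ref{lem:slope}.

There is a point $e\in\mathbb B$ with $e_j=p_j(t)$ for $j<i$ and $e_i\ne p_i(t)$, whose orbit avoids $W$ and lands on a repelling cycle. To see this, choose the coordinates $e_j$ with $j\ge i$ successively. The orbit of $(e_1,\dots,e_{j-1})$ is finite, and $R_j$ has finitely many zeros over it. Take a repelling cycle of the return map that is not met by the forward orbits of these zeros. Its preimages are dense in the support of the measure in $(**)$. That support passes close to $p_j(t)$ if the earlier coordinates were chosen close enough to those of $p(t)$.

The orbit of $e$ avoids the critical locus, so $e$ continues to a holomorphic preperiodic point $e(s)$ near $t$. In a small fixed neighborhood of $t$, the sets
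\[
\Delta^L=\{s:\ a'_{n_1}(s)=\psi_s^L(e(s))\}
\]
are, for large $L$, discs that converge as graphs to a disc $\Delta\subset\Delta_t$. They consist of good parameters. The orbits of $a'$ over them stay in one compact subset of $T\setminus W$. Since $G_a$ is not harmonic on $\Delta$ near $t$, there are active parameters $t_L\in\Delta^L$ tending to $t$.

\smallskip\noindent\textbf{Step II: $t_L\in\mathcal F$ for large $L$.}
Otherwise $R(P_{n_L})\equiv0$ on $\Delta^L$ for infinitely many $L$. Since $t\in\mathcal F$, we have $n_L\to\infty$. View $a_{n_L}|_{\Delta^L}$ as functions on a fixed disc. They do not form a normal family, because $d^{-n_L}\log^+|a_{n_L}|$ converges to the non-harmonic function $G_a|_\Delta$.

By Zalcman's lemma \cite{Za75}, suitable rescalings of a subsequence converge to a nonconstant entire function. By Lemma \ref{lem:slope} and \eqref{eq:slope}, $|b_n|\le C\max(1,|a_n|)^c$ on the $\Delta^L$. So after extraction, the same rescalings of $b_{n_L}$ converge too. The rescaled maps to $T$ are bounded, so they converge to a constant outside $W$. We obtain a nonconstant entire curve in one fiber of $\{R=0\}$. This is impossible, because every component of that fiber is hyperbolic.

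\smallskip\noindent\textbf{Step III: density.}
For $t\in\mathcal F$, let $V_i(t)$ be the Zariski closure of the smooth germ at $t$ defined by the first $i$ coordinates of the equation $a'_{n_1}=p$. Thus $V_{r-1}(t)=C_t$ and $V_0(t)=S$. Let $X$ be the Zariski closure of $\bigcup_{t\in\mathcal F}C_t$. Suppose that $V_i(t)\subseteq X$ for all $t\in\mathcal F$.

Apply Steps I and II to $t$ and $i$. The germs defining $V_i(t_L)$ extend to pairwise disjoint local hypersurfaces in $V_{i-1}(t)$, and these accumulate at $t$. They lie in $X$, so $V_{i-1}(t)\subseteq X$. By descending induction, $X=S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mathcal C^+$ be the constructible family over $T$ of pairs $(Z,\theta)$, where $Z\in\mathcal C$ has a branch $\theta x^c+o(x^c)$. It is invariant under $(Z,\theta)\mapsto(F(Z),h_c(\theta))$. By Lemma \ref{lem:puiseux}(b), there is a dense open $T^\circ\subseteq T$ over which each value of $\theta$ belongs to only finitely many curves. In particular, the fibers of $\mathcal C^+$ over $T^\circ$ have dimension at most one.

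The triangular family $(g,h_c)$ has fewer than $\nu$ non-free variables. Indeed, if $\nu\ge2$, then two non-free variables $x,y$ have been replaced by one. If $\nu=1$, then $c>\alpha$ and all its variables are free.

Each curve $C$ of Proposition \ref{prop:dense} lifts, through $Z_0$ and one of its branches, to a curve in the restriction of $\mathcal C^+$ to the graph of $a'$. The point $(a',\theta)$ is preperiodic for $(g,h_c)$ on this lift, because $(Z_n)$ is eventually periodic. Let $S'$ be an irreducible component, dominating $S$, of the closure of these lifts. Over the generic point of $S'$, the curve $Z$ lies in $\mathcal C$ and passes through $P$.

We now work over $\overline{\Qb(S)}$. The points $P_n$ that lie over the complement of $T^\circ$ are contained in a hypersurface, so we may ignore them.

Suppose that $\dim S'=r$. The lifted curves are dense in $S'$ and have codimension $r-1$. By minimality of $\nu$, the orbit of $(a',\theta)$ is not dense in $\A^r$. After shrinking $T^\circ$, its closure has finite fibers over $T^\circ$. The corresponding members of $\mathcal C^+$ are then finite in number over each point. They sweep out a set of dimension at most $r$ that contains the $P_n$.

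Suppose that $\dim S'>r$. Then infinitely many members of $\mathcal C^+$ pass through $P$, and hence through each $P_n$. In a family of irreducible curves of dimension at most one, only finitely many points lie on infinitely many members. So the $P_n$ lie in a constructible set with finite fibers over $T^\circ$.

In both cases the orbit of $P$ is not dense in $\A^{r+1}$, a contradiction. With Proposition \ref{prop:reduce}, this proves Theorem \ref{thm:main}. \qed

\subsection{Implication for Conjecture \ref{conj:DM}}

\begin{proof}[Proof of Theorem \ref{thm:DM}]
The variety $\mathcal X$ lies in a preperiodic variety of relative dimension $\rho(\mathcal X)$. So $r_{\Phi,\mathcal X}\le\rho(\mathcal X)$, and the results of \cite{DM24} quoted after Conjecture \ref{conj:DM} give (b)$\Rightarrow$(c)$\Rightarrow$(a).

Assume (a). After a finite base change, all the maps are monic. In homogeneous coordinates, each projective factor is the union of the invariant affine spaces $\{x_0=\dots=x_{j-1}=0,\ x_j\ne0\}$. On each of these, $\Phi$ is again a regular skew product. A dense open subset $X$ of $\mathcal X$ lies in a product of such affine spaces. Regard $X$ as a parameter space, with its tautological marked point $P$.

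We have $\rho(P)=\rho(\mathcal X)$. Indeed, the periodic components of the orbit closure of $P$ have dense periodic points \cite{Fa03}. They are therefore defined over $\overline{\C(S)}$, and together with their conjugates they contain all large iterates of the generic fiber of $\mathcal X$.

Choose a preperiodic parameter outside the closed set of Theorem \ref{thm:main}, and apply Proposition \ref{prop:chain} to it. The resulting subvariety has codimension $k\ge\rho(\mathcal X)$. So for an ample $H$,
\[
L_{i_1}\cdots L_{i_k}\cdot H^{\dim X-k}>0 .
\]
Let $L_\Phi$ be the class on $X$ whose Green function is the sum of the Green functions of the factors. Each $L_\Phi-L_i$ is effective, so $L_\Phi^k\cdot H^{\dim X-k}>0$. By (H2), $\hat T_\Phi^{\,k}\wedge[\mathcal X]\ne0$. Hence $\rho(\mathcal X)\le k\le r_{\Phi,\mathcal X}\le\rho(\mathcal X)$, which proves (b).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:DMM}, \ref{cor:Zhong} and \ref{cor:curve}]
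If $S$ is a point, then (b) forces $\rho(\mathcal X)=\dim\mathcal X$, so $\mathcal X$ is preperiodic. In Corollary \ref{cor:Zhong}, preperiodic points are dense in $\mathcal X_s^n$ for a dense set of $s$ by \cite{Fa03}. They are therefore dense in $\mathcal Y$, and Theorem \ref{thm:DM} applies to $\Phi^{\times n}$. Corollary \ref{cor:curve} is Theorem \ref{thm:main} for the triangular family $F\times\dots\times F$.
\end{proof}

\begin{thebibliography}{GNY19}

\bibitem[Ba06]{Ba06} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. 13 (2006).

\bibitem[BD11]{BD11} M. Baker and L. DeMarco, \emph{Preperiodic points and unlikely intersections}, Duke Math. J. 159 (2011).

\bibitem[BD13]{BD13} M. Baker and L. DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi 1 (2013).

\bibitem[Be05]{Be05} R. Benedetto, \emph{Heights and preperiodic points of polynomials over function fields}, Int. Math. Res. Not. (2005).

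\bibitem[BE09]{BE09} X. Buff and A. Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem[DM24]{DM24} L. DeMarco and N. M. Mavraki, \emph{The geometry of preperiodic points in families of maps on $\P^N$}, arXiv:2407.10894.

\bibitem[Du13]{Du13} R. Dujardin, \emph{The supports of higher bifurcation currents}, arXiv:1202.3249.

\bibitem[DFR]{DFR} R. Dujardin, C. Favre and M. Ruggiero, \emph{On the dynamical Manin--Mumford conjecture for plane polynomial maps}, arXiv:2312.14817.

\bibitem[Fa03]{Fa03} N. Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003).

\bibitem[FG22]{FG22} C. Favre and T. Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Ann. of Math. Stud. 214, 2022; arXiv:2004.13801.

\bibitem[GT26]{GT26} T. Gauthier and J. Taflin, \emph{Sparsity and uniformity in dynamical Manin--Mumford problems}, arXiv:2610.15169.

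\bibitem[GNY]{GNY19} D. Ghioca, K. D. Nguyen and H. Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\P^1)^n$}, Compos. Math. 154 (2018).

\bibitem[Guo]{Guo} R. Guo, \emph{An integration formula of Chern forms on quasi-projective varieties}, arXiv:2309.03692.

\bibitem[JX26]{JX26} Z. Ji and J. Xie, \emph{A proof of DAO}, arXiv:2612.28537.

\bibitem[La84]{La84} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

\bibitem[Mo00]{Mo00} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. 140 (2000).

\bibitem[NZ26]{NZ26} C. Noytaptim and X. Zhong, \emph{Unlikely intersections in families of polynomial skew products}, arXiv:2604.04881.

\bibitem[Xie15]{Xie15} J. Xie, \emph{Intersections of valuation rings in $k[x,y]$}, Proc. Lond. Math. Soc. 111 (2015).

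\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Za75]{Za75} L. Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly 82 (1975).

\bibitem[Zho25]{Zho25} X. Zhong, \emph{Polynomial endomorphisms of $\A^2$ with many periodic curves}, arXiv:2508.13873.

\end{thebibliography}

\end{document}
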